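\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{orbit}{Period-orbit theorem}
\newtheorem*{axs}{Ax--Schanuel theorem}
\theoremstyle{remark}
\newtheorem{example}{\bf Example}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\begin{document}

\title[Attractor points of Calabi--Yau threefolds]{Attractor points of Calabi--Yau threefolds: Transcendence~as~the~rule}
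\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Moore's attractor conjecture fails for Calabi--Yau threefolds. In the pencil attached to the squares of Ap\'ery's numbers the attractor points are dense, but only finitely many of them are algebraic. The transcendence input is the recent period-orbit theorem of OpenAI, which we combine with a $2$-adic finiteness theorem for reducible Galois representations.
\end{abstract}

\maketitle

\begin{flushright}
\footnotesize All that glisters is not gold.\\
\textsc{W.~Shakespeare}, \emph{The Merchant of Venice}
\end{flushright}

\section{Introduction}
\label{s1}

A Calabi--Yau threefold $X$ will always be smooth and projective. It is called an \emph{attractor} if there is a class
\begin{equation}
\label{attr}
0\ne\gamma\in H^3(X,\Z)\cap\bigl(H^{3,0}(X)\oplus H^{0,3}(X)\bigr).
\end{equation}
The attractor has \emph{rank two} if there are two independent such classes.

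\smallskip
Condition \eqref{attr} comes from the theory of supersymmetric black holes \cite{FKS}. It selects countably many points of the moduli space. In 1998 Moore \cite[Section~8.2]{Mo} conjectured that, like singular moduli, these points are algebraic: \emph{every attractor is defined over a number field}. He verified this in examples built from elliptic curves and K3 surfaces, and Lam \cite{La} treated Calabi--Yau variations on Shimura varieties. Algebraic attractors of rank two have been studied intensively since \cite{COES}; see \cite{CS,Du} for recent work. In the opposite direction, Lam and Tripathy \cite{LT} showed that the Zilber--Pink conjecture would give counterexamples to the analogous statement in all odd dimensions other than $1$, $3$, $5$ and $9$. They use abelian varieties attached to the Hodge structure, and their method leaves out Moore's own case of threefolds.

Our aim is to disprove the conjecture in dimension three. We use the pencil $X_t$ of twisted fibre squares of the elliptic modular surface of level~$5$. Its holomorphic period is
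$$
\sum_{n=0}^\infty\biggl(\sum_{k=0}^n\binom nk^2\binom{n+k}k\biggr)^2t^n,
$$
which is case 101 in the table \cite{AESZ}. The member $X_t$ is a Calabi--Yau threefold with $h^{2,1}=1$ whenever $t\,\delta(t)\ne0$, where
$$
\delta(t)=(t+1)(t^2-123t+1).
$$

\begin{theorem}
\label{th1}
The parameters $t$ for which $X_t$ is an attractor are dense in $\C$, and only finitely many of them are algebraic. For all the remaining ones, the attractor $X_t$ has no model over a number field.
\end{theorem}

As in \cite{LT}, the proof has two halves: an algebraic attractor is special in some way, and special points are scarce. The first half rests on the period-orbit theorem \cite[Theorem~7.3]{OA}. That theorem appeared in a preprint in December 2026. We state it in Section~\ref{s5} and use it without reproving it. The second half is the following result, which is independent of \cite{OA}.

\begin{theorem}
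\label{th2}
For all but finitely many $t\in\Qb$, every open subgroup of $\Gal(\Qb/\Q(t))$ acts absolutely irreducibly on $H^3_{\text{\rm\'et}}(X_{t,\Qb},\Q_2)$.
\end{theorem}

For parameters of bounded degree this follows from the open image theorem of Cadoret and Tamagawa \cite{CT}. Nothing bounds the degree of an attractor point, so we need all degrees at once. The prime $2$ is imposed on us by \cite{OA}, and the pencil is chosen for its behaviour at that prime.

Several ideas in the proof of Theorem~\ref{th2} are borrowed. Comparing a $p$-adic period map with the complex one through the Ax--Schanuel theorem \cite{BT} is due to Lawrence and Venkatesh \cite{LV}. Treating unramified points with Frobenius and ramified points with inertia is familiar from the Manin--Mumford problem; see Coleman \cite{Co}. The functional equation behind Lemma~\ref{l4} is of the kind introduced by Dwork \cite{Dw}.

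Section~\ref{s2} describes the pencil and Section~\ref{s3} its Frobenius structure. We prove Theorem~\ref{th2} in Section~\ref{s4} and Theorem~\ref{th1} in Section~\ref{s5}. Section~\ref{s6} lists what the method leaves open.

\section{The Ap\'ery pencil}
\label{s2}

Let $\cE\to\PP^1$ be the universal generalised elliptic curve over $X_1(5)$,
\begin{equation}
\label{tate}
y^2+(1-u)xy-uy=x^3-ux^2,\qquad\Delta=u^5(u^2-11u-1).
\end{equation}
The surface $\cE$ is smooth and projective over $\Z[1/5]$. Its singular fibres are pentagons over $u=0,\infty$ and nodal cubics over the other two zeros of $\Delta$. The fibres over $u$ and $-1/u$ are isomorphic. Let $\omega_u$ be the invariant differential of \eqref{tate}. The form $\omega_u\wedge\d u/u$ has simple poles along the pentagon $u=0$, has double residues $\pm1$ at its vertices, and has no other zeros or poles.

Consider the function $t=uv$ on $\cE\times\cE$. Its zeros and poles together form a reduced divisor with simple normal crossings, and its divisor of zeros is anticanonical. Blow up, one after another, the intersections of a component of the zeros with a component of the poles. This gives a smooth projective scheme $\cX$ over $\Z[1/5]$ and a morphism $t\colon\cX\to\PP^1$ with anticanonical fibres $X_t$. The blow-ups are locally toric, and along the normal crossings divisor $t$ is locally a monomial with exponents $\pm1$. Hence, in every characteristic other than $5$, the critical points of $t$ are as follows.
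\begin{itemize}
\item The fibres over $0$ and $\infty$ are reduced with simple normal crossings. The fibre over $0$ has $25$ quadruple points.
\item There are four more critical points, the pairs of nodes of the nodal cubics. They are non-degenerate. Two lie over $t=-1$, and one lies over each of the other roots of $\delta$.
\end{itemize}
We call the roots of $\delta$ \emph{conifold points}, and we put $B=\PP^1\setminus\{0,\infty,\ \delta=0\}$. Modulo $2$ the five deleted points become the five points of $\PP^1(\F_4)$; in particular, they stay distinct.

For $t\in B$ the threefold $X_t$ is a projective small resolution of the fibre product of two rational elliptic surfaces. By Schoen's formulae \cite{Sc} it is Calabi--Yau with $h^{1,1}=51$ and Euler number $100$, so $h^{2,1}=1$. The map $(u,v)\mapsto(-1/u,-1/v)$ identifies $H^3(X_t)$ with $H^3(X_{1/t})$.

Let $\cH$ be the rank $4$ bundle $H^3_{\rm dR}(X_t)$ on $B$, with its Gauss--Manin connection, Hodge filtration $\Fil$ and algebraic cup product pairing $\langle\ ,\ \rangle$. The line $\Fil^3$ is generated by
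$$
\Omega=\Bigl(\omega_u\wedge\frac{\d u}u\wedge\omega_v\wedge\frac{\d v}v\Bigr)\Big/\frac{\d t}t.
$$
Primes denote derivatives in $t$. By Griffiths transversality $\langle\Omega,\Omega'\rangle=\langle\Omega,\Omega''\rangle=0$. The Gram determinant of $\Omega,\Omega',\Omega'',\Omega'''$ is therefore $Y^4$, where
$$
Y=\langle\Omega,\Omega'''\rangle\in\Z[1/5]\bigl[t,1/(t\,\delta)\bigr].
$$

\begin{lemma}
\label{l1}
We have $Y\not\equiv0\pmod2$. The monodromy is maximally unipotent at $0$ and $\infty$, and is a non-trivial transvection at each conifold point. The monodromy group is Zariski dense in $\Sp_4$.
\end{lemma}

\begin{proof}
The form $\Omega$ is a section of the canonical extension of $\cH$ at $t=0$. So $t^3Y$ is regular there, with value $y_0=\langle\Omega,R^3\Omega\rangle\in\Q$, where $R$ is the residue of the connection. Put $L=\log|1/t|$. By the nilpotent orbit theorem,
$$
\biggl|\int_{X_t}\Omega\wedge\overline\Omega\biggr|=|y_0|\,\frac{(4\pi L)^3}6+O(L^2).
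$$
Near a quadruple point we have $t=z_1z_2z_3z_4$, and $\Omega$ is $\prod_{i\le3}\d z_i/z_i$ times a function with value $\pm1$ at the point. Each such point contributes $(4\pi L)^3/6+O(L^2)$ to the integral, and the rest of $X_t$ contributes $O(L^2)$. Thus $y_0=\pm25$. This gives $Y\not\equiv0\pmod 2$ and $R^3\ne0$. The point $\infty$ is symmetric to $0$.

At a conifold point $a$ the integral of $\Omega$ over a vanishing cycle is asymptotic to a non-zero multiple of $t-a$. By the Picard--Lefschetz formula, the logarithm of the monodromy is non-zero and has square zero. The class $\Omega$ survives on a resolution of the nodal fibre. Hence the weight $3$ part of the limit mixed Hodge structure has rank at least $2$, and the logarithm has rank one.

The connected algebraic monodromy group is semisimple and contains a regular unipotent element. It is therefore $\Sp_4$ or $\Sym^3\operatorname{SL}_2$, and the latter contains no transvection.
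\end{proof}

The period curve $t\mapsto[\Omega(t)]\in\PP^3$ is defined locally, in a flat frame. We need its classical differential invariant \cite{Wi}.

\begin{lemma}
\label{l2}
There is a non-constant $J\in\Q(t)$ with the following property. If a projective transformation maps a germ of the period curve to another one, by $\Omega(x)\mapsto\Omega(y(x))$ with $y$ non-constant, then $J(y(x))=J(x)$.
\end{lemma}

\begin{proof}
The section $f=Y^{-1/2}\Omega$ satisfies $\langle f,f'\rangle=\langle f,f''\rangle=0$ and $\langle f,f'''\rangle=1$. Differentiating these relations shows that its equation has the form
$$
f''''+10Qf''+10Q'f'+(9Q^2+3Q''+\Theta)f=0,\qquad Q,\Theta\in\Q(t).
$$
Without the term $\Theta$ this is the symmetric cube of $g''+Qg=0$. So $\Theta\ne0$ by Lemma~\ref{l1}. Change the variable to $w$ and renormalise $f$. The coefficients transform by
$$
Q\,\d t^2=Q_w\,\d w^2+\tfrac12\{w,t\}\,\d t^2,\qquad\Theta\,\d t^4=\Theta_w\,\d w^4,
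$$
where $\{w,t\}$ is the Schwarzian derivative. Choose $w$ with $\Theta_w=1$ and put
$$
J=Q_w^2=\bigl(Q-\tfrac12\{w,t\}\bigr)^2/\Theta.
$$
This is a rational function of $t$, and it depends only on the unparametrised curve up to projective transformations. If $J$ were constant, the equation would have constant coefficients in $w=\int\Theta^{1/4}\d t$. It would then be solvable by quadratures, contrary to Lemma~\ref{l1}.
\end{proof}

We write $m$ for the degree of $J$.

\section{Frobenius at the prime $2$}
\label{s3}

Let $W=W(\overline\F_2)$ and $K=W[1/2]$, and normalise the absolute value on $\C_2$ by $|2|=1/2$. Let $\sigma$ be the Frobenius of $W$, extended to an isometric automorphism of $\C_2$. Each residue disc of $\PP^1$ is given a centre $a$. This is the singular point of the pencil if the disc contains one, and the Teichm\"uller point otherwise. In the second case we call the disc \emph{good}. Put $T=t-a$ (or $T=1/t$ at infinity) and $A=W[[T]]$, and extend $\sigma$ to $A$ by $T\mapsto T^2$.

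We use three standard facts.

\smallskip
(A) \emph{The bundle $\cH$ is an overconvergent $F$-isocrystal} \cite{Be}. Put
$$
B_\rho=\{t:|t|=1,\ |\delta(t)|\ge\rho\}.
$$
For every $r<1$ there is $\rho\in(r,1)$ such that parallel transport from $x$ to $y$ is analytic on the affinoid $x\in B_\rho$, $|y-x|\le r$. On $B_1$ there is a horizontal analytic similitude $\Phi\colon\cH_{x^2}\to\cH_x$, the Frobenius. (All radii are taken in $2^\Q$.)

\smallskip
(B) \emph{Each residue disc carries a $(\varphi,N)$-module $D_a$ over $K$.} The pencil is smooth over $A$ on a good disc and semistable on the discs at $0$ and $\infty$. On a conifold disc it has local equation $z_1z_2+z_3z_4=T$. It becomes semistable over $W[[\sqrt T]]$ once the nodes are blown up, because the quadric $z_1z_2+z_3z_4=z_5^2$ is smooth in characteristic $2$ as well.

Log crystalline cohomology \cite{HK} gives the canonical extension of $\cH$ a horizontal $\sigma$-linear Frobenius $\varphi$, with $\langle\varphi x,\varphi y\rangle=8\sigma\langle x,y\rangle$. Let $D_a$ be the fibre at the centre and $N$ the residue, so that $N\varphi=2\varphi N$. Every $s\in\ker N$ extends uniquely to a flat section on the whole open disc, compatibly with $\varphi$. We denote the extension by $s$ again. On good discs $N=0$, and $\Phi$ respects the slope decompositions of the spaces of flat sections.

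\smallskip
(C) \emph{Comparison.} Let $x\in B(\Qb_2)$ lie in the disc with centre $a$, and put $V_x=H^3_{\text{\rm\'et}}(X_{x,\Qb_2},\Q_2)$. Over a finite extension of $K$ the representation $V_x$ is semistable, and $D_{\rm st}(V_x)\cong D_a$, with $N$ rescaled by a non-zero constant. The isomorphism $D_{\rm st}(V_x)\otimes\C_2\cong\cH_x\otimes\C_2$ respects the pairings, and on $\ker N$ it is evaluation of flat sections at $x$.

For good discs this is crystalline comparison together with \cite{BO}. For the other discs it is semistable comparison \cite{Ts,CK} together with base change in log crystalline cohomology. Indeed, the Hyodo--Kato isomorphism \cite[Section~5]{HK} is given by the unique Frobenius equivariant section over the divided power envelope of the point. On $\ker N$ the flat sections of (B) pull back to such a section.

\begin{lemma}
\label{l3}
The slopes of $\varphi$ on $D_a$ are
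\begin{align*}
&(0,1,2,3)&&\text{for $a=0,\infty$},\\
&(1,\tfrac32,\tfrac32,2)&&\text{for $a=-1$},\\
&(0,1,2,3)\ \text{or}\ (0,\tfrac32,\tfrac32,3)&&\text{for all other $a$}.
\end{align*}
In particular, every slope space is a simple isocrystal, so every $\varphi$-stable subspace is a sum of slope spaces.
\end{lemma}

\begin{proof}
The slopes are symmetric about $3/2$, and $N$ lowers them by $1$. This settles $a=0,\infty$, where $N^3\ne0$.

Next we compute the Hasse invariant. Let $\bar t\in\overline\F_2^\times$, and let $Z$ be the fibre $X_{\bar t}$ with its nodes, if any, blown up. Nodes are rational singularities, so $H^*(Z,\cO)$ can be computed on the fibre product, by projecting to the $u$-line. The higher direct images of $\cO$ are $\cO(-1)^2$ and $\cO(-2)$. Hence $H^1(Z,\cO)=H^2(Z,\cO)=0$.

Let $\eta_u,\eta_v$ be dual to $\omega_u,\omega_v$. Then $H^3(Z,\cO)$ is the space of Laurent polynomials in $u$ times $\eta_u\eta_v$, modulo those without constant term. The class $\eta_u\eta_v$ is dual to $\Omega$. The Hasse invariant of \eqref{tate} is $1+u$. So Frobenius acts on $\eta_u\eta_v$ by the constant term of $(1+u)(1+\bar t/u)$, that is, by
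\begin{equation}
\label{hasse}
1+\bar t.
\end{equation}
For $\bar t\ne1$ the Artin--Mazur formal group of $Z$ therefore has height one \cite{AM}. Thus $H^3_{\rm cris}(Z)$ has exactly one slope below $1$, and this slope is $0$. That settles the good discs.

On a conifold disc the semistable special fibre consists of $Z$ and one or two quadric threefolds, each meeting $Z$ in $\PP^1\times\PP^1$. The weight spectral sequence \cite{Mok} shows that $\gr_2D_a$ has slope $1$, that $\gr_4D_a$ has slope $2$, and that $\gr_3D_a=H^3_{\rm cris}(Z)$. There are no other graded pieces. We have $N\ne0$, and $H^3_{\rm cris}(Z)\ne0$ because $Z$ lifts to a threefold with a holomorphic $3$-form. So the dimensions of $\gr_2,\gr_3,\gr_4$ are $1,2,1$. For $a\ne-1$ the middle piece has slopes $0$ and $3$, by the previous paragraph.

For $a=-1$ the fibres of $\cE$ over $u$ and $v=-1/u$ are isomorphic. The lift of $Z$ is then a model of the Kuga--Sato threefold of $\Gamma_1(5)$. Its $H^3$ belongs to the weight $4$ form
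$$
q\prod_{n\ge1}(1-q^n)^4(1-q^{5n})^4=q-4q^2+\dotsb.
$$
By \cite{De,KM} the Frobenius polynomial at $2$ is $z^2+4z+8$, both of whose slopes are $3/2$.
\end{proof}

From now on $a\ne0,\infty$. For $0\ne s\in\ker N$ put
$$
F_s=\langle\Omega,s\rangle\in K[[T]].
$$
This series converges on the open unit disc, and it is non-zero because $Y\ne0$. Write $\|F\|_\rho$ for the supremum of $|F|$ on $|T|\le\rho$. Write $n(F;\xi,r)$ for the number of zeros of $F$ in $|T-\xi|\le r$, counted with multiplicity.

\begin{lemma}
\label{l4}
There is $\rho_0<1$, independent of the disc and of $s$, such that
\begin{align}
\label{norm}
\|F_{\varphi s}\|_\rho&\le2\,\|F_s\|_{\rho^2}&&\text{for $\rho_0\le\rho<1$},\\
\label{count}
n(F_{\varphi s};\xi,r)&=2\,n\bigl(F_s;\sigma^{-1}(\xi^2),r^2\bigr)&&\text{for $\rho_0\le r<|\xi|<1$}.
\end{align}
\end{lemma}

\begin{proof}
Define $e_0,\dots,e_3$ by $\langle\Omega^{(i)},e_j\rangle=\delta_{ij}$. Then $s=\sum_jF_s^{(j)}e_j$, and so
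\begin{equation}
\label{dwork}
F_{\varphi s}=\sum_{j=0}^3h_j\,\sigma\bigl(F_s^{(j)}\bigr),\qquad h_j=\langle\Omega,\varphi e_j\rangle.
\end{equation}
Let $\hat A$ be the $2$-adic completion of $A[1/T]$. By Lemma~\ref{l1}, $Y$ is a unit of $\hat A$. Hence the $e_j$ are $\hat A$-linear combinations of the $\Omega^{(i)}$, and they come from the integral de Rham cohomology of the smooth family over $\hat A$.

On integral classes, $\langle\Omega,\cdot\rangle$ is the projection to $H^3(\cO)$ followed by Serre duality. Modulo $2$ the map $\varphi$ is the absolute Frobenius, which commutes with this projection. So \eqref{hasse} gives
$$
h_0\equiv1+t,\qquad h_1\equiv h_2\equiv h_3\equiv0\pmod{2\hat A}.
$$

On all but finitely many discs the family is smooth and $Y$ is a unit of $A$. There $h_0\in A^\times$ and $h_1,h_2,h_3\in2A$. On the remaining discs the $h_j$ lie in the fraction field of $A$. (On a conifold disc they lie in the fraction field of $W[[\sqrt T]]$ and also in $\hat A$, so they are even in $\sqrt T$.) By Weierstrass preparation, $|h_j(T)|$ tends to the norm of $h_j$ in $\hat A$ as $|T|\to1$. We may therefore choose $\rho_0<1$ with $\rho_0^6>2/3$ such that on every disc
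$$
0<|h_0|\le2,\qquad|h_j|\le\tfrac23|h_0|\quad(j=1,2,3)\qquad\text{for $\rho_0\le|T|<1$}.
$$

For $r>1/2$ the map $T\mapsto T^2$ sends the disc $|T-\xi|\le r$ onto the disc of radius $r^2$ about $\xi^2$, with degree $2$. On a disc of radius $r^2$, differentiation multiplies the supremum norm by at most $r^{-2}$. So on $|T-\xi|\le r$ we have
$$
F_{\varphi s}=h_0\bigl(\sigma(F_s)+G\bigr),\qquad\sup|G|\le\tfrac23r^{-6}\sup|\sigma(F_s)|<\sup|\sigma(F_s)|.
$$
Hence $F_{\varphi s}$ and $\sigma(F_s)$ have equally many zeros in this disc, which is \eqref{count}. The same estimate on the circle $|T|=\rho$ gives \eqref{norm}.
\end{proof}

\section{Special points}
\label{s4}

By the \emph{Hodge numbers} of a de Rham representation we mean the jumps of its Hodge filtration. Those of $V_x$ are $0,1,2,3$. Call $x\in B(\Qb_2)$ \emph{special} if $V_x$ has a subspace of dimension $d\in\{1,2\}$ that is stable under an open subgroup of $\Gal(\Qb_2/\Q_2(x))$ and whose Hodge numbers have sum at least $3d/2$. Galois conjugates of special points are special. We shall prove that there are only finitely many special points.

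Let $x$ be special. By (C), the subspace gives a $(\varphi,N)$-stable subspace $E\subset D_a$ whose slopes and Hodge numbers have the same sum. For $a=0,\infty$ the only stable subspaces of dimension $1$ and $2$ are $\ker N$ and $\ker N^2$. Their slope sums are $0$ and $1$, so $x$ does not lie in these two discs.

On the other discs $N$ has rank at most one. If $E\not\subset\ker N$, then $E\supset\operatorname{im}N$ and so $E^\perp\subset\ker N$. In either case $E$ spreads out to a flat subbundle of $\cH$ on the disc, defined over $K$. Its fibre at $x$ is the subspace given by (C). By Lemma~\ref{l3} there are finitely many possible $E$ on each disc.

If the Hodge numbers of $E$ are $\{1,2\}$, replace $E$ by $E^\perp$, whose Hodge numbers are $\{0,3\}$. Now either $3$ is a Hodge number of $E$, or $E$ is a line with Hodge number $2$. Thus one of the following holds:
\begin{equation}
\label{types}
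\text{(I)}\quad\Omega(x)\in E_x,\ \dim E\le2;\qquad\text{(II)}\quad E_x\subset\Fil^2\cH_x,\ \dim E=1.
\end{equation}

Put $E'=E^\perp$ in case (I) and $E'=E$ in case (II). Then $\Omega(x)$ is orthogonal to $E'_x$. The part of $E'$ of smallest slope is killed by $N$. By the Dieudonn\'e--Manin theorem it contains a vector $s$ with
\begin{equation}
\label{eigen}
s\ne0,\qquad\varphi^2s=2^js,\quad0\le j\le6,\qquad F_s(x)=0.
\end{equation}
The vector $s$ can be chosen to depend only on $E'$. Consequently \emph{a closed disc $|T|\le\rho<1$ contains only finitely many special points}. It remains to control the points near the boundaries of the residue discs, and the number of residue discs. For both we use the following special case of \cite[Theorem~1.1]{BT}.

\begin{axs}
Consider a polarised integral variation of Hodge structure on a smooth complex variety $S$, with connected algebraic monodromy group $M$. Let $\check{\mathcal D}$ be the compact dual of its period domain for $M$, and let $C\subset\check{\mathcal D}$ be an irreducible subvariety. Let $U$ be an irreducible analytic germ in $S$ which a branch of the period map sends into $C$. If $\dim U>\dim S-\operatorname{codim}C$, then $U$ lies in an irreducible subvariety of $S$ whose connected algebraic monodromy group is a proper subgroup of $M$.
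\end{axs}

Let $\mathfrak A$ be an affinoid subdomain of $B^4$ over $\C_2$, with coordinates $x_1,\dots,x_4$. Let $g_i\colon x_i^*\cH\to x_1^*\cH$ be horizontal similitudes on $\mathfrak A$. Call a point of $\mathfrak A$ \emph{aligned} if the four lines $g_i\Fil^3\cH_{x_i}$ lie in a plane, or if the four planes $g_i\Fil^2\cH_{x_i}$ contain a common line.

\begin{lemma}
\label{l5}
There is a finite set $\Sigma\subset\C_2$ such that every aligned point of $\mathfrak A$ satisfies $x_i\in\Sigma$ for some $i$, or $J(x_i)=J(x_j)$ for some $i\ne j$.
\end{lemma}

\begin{proof}
The aligned points form a closed analytic subset of an affinoid, so it has finitely many irreducible components. It suffices to show that on each component some $x_i$ is constant or some $J(x_i)-J(x_j)$ vanishes identically.

Suppose that a component has neither property; in particular, it has positive dimension. Choose a general point $z$ on it. In formal flat frames at $z$ the $g_i$ are constant matrices. The aligned locus is then defined by polynomial equations in the Taylor series of the Hodge flags, and these series are determined by the algebraic connection $\cH$. Apply a field isomorphism $\C_2\cong\C$. The same equations now define a convergent complex germ $U\subset B^4(\C)$ with the same completion. It has positive dimension, no $x_i$ is constant on it, and no $J(x_i)-J(x_j)$ vanishes on it.

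The variation $\bigoplus_ix_i^*\cH$ on $B^4$ has $M=\Sp_4^4$, and $\check{\mathcal D}$ is the fourth power of the flag variety of $\Sp_4$. Four collinear points of $\PP^3$ form a subvariety of codimension $4$. Four Lagrangian planes with a common line depend on $3+4$ parameters out of $12$, which gives codimension $5$. So the period map sends $U$ into a subvariety of codimension at least $4$. By the Ax--Schanuel theorem, $U$ lies in an irreducible subvariety $S'$ whose monodromy group is a proper subgroup of $\Sp_4^4$.

This group surjects onto each factor, because no $x_i$ is constant on $S'$. The Lie algebra $\mathfrak{sp}_4$ is simple and has only inner automorphisms. By the Goursat--Ribet lemma, two of the irreducible local systems $x_i^*\cH$ and $x_j^*\cH$ become isomorphic on a finite cover of an open subset of $S'$. By the theorem of the fixed part, the one-dimensional space of such isomorphisms is a Hodge structure of weight $0$. It has type $(0,0)$, so the isomorphism preserves $\Fil^3$. Lemma~\ref{l2} gives $J(x_i)=J(x_j)$ on $S'$, a contradiction.
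\end{proof}

\begin{theorem}
\label{th3}
There are only finitely many special points in $B(\Qb_2)$.
\end{theorem}

\begin{proof}
Choose $k$ with $2^k\ge33m$, then $r<1$ with $r^{2^k}\ge\rho_0$, and then $\rho\in(r,1)$ as in (A). Let $x$ be special, put $\xi=T(x)$, and take $E$ and $s$ as in \eqref{types} and \eqref{eigen}. Write $F=F_s$.

\smallskip
\emph{Points near the boundary: $|\xi|>\rho$.} Write $|\xi|=2^{-v}$. Two applications of \eqref{norm}, together with \eqref{eigen}, give
$$
\|F\|_{|\xi|^{1/4}}=2^j\|F_{\varphi^2s}\|_{|\xi|^{1/4}}\le2^8\|F\|_{|\xi|}.
$$
Let $\nu$ be the number of zeros of $F$ in $|T|\le|\xi|$. The Newton polygon of $F$ shows that $\frac34v\nu\le8$. Let $e=[K(\xi):K]$. Since $v$ is a positive multiple of $1/e$, we obtain
\begin{equation}
\label{few}
\nu<11/v\le11e.
\end{equation}

The $e$ conjugates of $\xi$ over $K$ are zeros of $F$. The map $\varphi$ is bijective on $\ker N$, so $k$ applications of \eqref{count} show that $2^k$ divides $n(F;\xi',r)$ for each conjugate $\xi'$. These numbers are positive. By \eqref{few}, the conjugates are therefore distributed among fewer than $11e/2^k$ disjoint discs of radius $r$. One of these discs contains more than $2^k/11\ge3m$ of them. So $x$ has four conjugates $x_1,\dots,x_4$ over $K$ that lie within distance $r$ of one another and have four distinct values $J(x_i)$.

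Since $E$ is defined over $K$, all four satisfy the same condition \eqref{types} with the same flat bundle $E$. Hence $(x_1,\dots,x_4)$ is an aligned point of the affinoid
$$
x_1\in B_\rho,\qquad|x_i-x_1|\le r,
$$
with the $g_i$ given by parallel transport. This affinoid does not depend on $x$. By Lemma~\ref{l5}, $x$ has a conjugate in a fixed finite set. That leaves finitely many possibilities for $x$.

\smallskip
\emph{Points near the centre: $|\xi|\le\rho$.} Each residue disc contains finitely many such points. So it suffices to bound the degree over $\F_2$ of the reduction of $x$, and we may assume that the disc is good. Let $\tau\in\Gal(\Qb_2/\Q_2)$ lift Frobenius, and put $x_i=\tau^{i-1}x$ for $i=1,\dots,4$. The centre satisfies $\tau a=a^2$. Hence $(x_1,\dots,x_4)$ lies in the affinoid
$$
x_1\in B_1,\qquad\bigl|x_i-x_1^{2^{i-1}}\bigr|\le\rho.
$$
Let $g_i$ be parallel transport from $x_i$ to $x_1^{2^{i-1}}$, followed by $i-1$ applications of $\Phi$.

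Each $x_i$ satisfies the same condition \eqref{types} as $x$, with a subspace having the same slopes as $E$. As $\Phi$ respects slopes, $g_i$ carries this subspace to $E_x$. So the point is aligned. By Lemma~\ref{l5}, apart from finitely many $x$, the value $J(x)$ is finite and is fixed by one of $\tau$, $\tau^2$, $\tau^3$. The residue degree of $\Q_2(J(x))$ is then at most $3$, and that of $\Q_2(x)$ is at most $3m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $t\in B(\Qb)$, and let $k$ be a number field containing $t$. Suppose that $\Gal(\Qb/k)$ preserves a non-zero proper $\Q_2$-subspace $U$ of $H^3_{\text{\rm\'et}}(X_{t,\Qb},\Q_2)$. Replacing $U$ by $U^\perp$ if necessary, we may assume that $d=\dim U\le2$.

The character $\det U$ is Hodge--Tate and pure of weight $3d$. Its transfer to $\Gal(\Qb/\Q)$ is Hodge--Tate as well, so it is a power of the cyclotomic character up to finite order. Comparing weights, we find that the Hodge number of $\det U$, averaged over the embeddings $k\to\Qb_2$, equals $3d/2$. For some embedding it is at least $3d/2$, and that embedding sends $t$ to a special point. By Theorem~\ref{th3} this happens for only finitely many $t$.

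For every other $t$, each open subgroup acts irreducibly over $\Q_2$, so its commutant is a division algebra. Fix an embedding $\Qb\to\Qb_2$. By (C) the commutant acts on some $D_a$ and commutes with $\varphi$. It therefore preserves each slope space. By Lemma~\ref{l3} one of these spaces is a line, and the endomorphism ring of a one-dimensional isocrystal is $\Q_2$. So the commutant is $\Q_2$, and the action is absolutely irreducible.
\end{proof}

\section{Attractor points}
\label{s5}

Here is the transcendence input. It is the part of \cite[Theorem~7.3]{OA} recorded in \cite[Section~8.1]{Di}, whose formulation we follow.

\begin{orbit}
Let $H$ be a finite direct sum of cohomology groups of smooth projective varieties over a number field $k\subset\C$. Let $\Pi$ be the matrix whose columns express a $k$-basis of $H_{\rm dR}$ in a $\Q$-basis of the Betti realisation $H_B$. The identity component of the Zariski closure of the image of $\Gal(\Qb/k)$ in $\operatorname{GL}(H_B\otimes\Q_2)$ is the scalar extension of a group $G\subset\operatorname{GL}(H_B)$ defined over $\Q$. Every polynomial with rational coefficients that vanishes at $\Pi$ vanishes at $g\Pi$ for all $g\in G(\C)$.
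\end{orbit}

\begin{proof}[Proof of Theorem~\ref{th1}]
\emph{Density.} Work in a flat frame of $V=H^3(X_t,\Q)$, near a point where $Y\ne0$. Consider the map
$$
(t,c)\mapsto c\,\Omega(t)+\overline{c\,\Omega(t)}\in V_{\mathbb R},\qquad c\in\C^\times.
$$
Its differential is invertible, because $\Omega$ and $\Omega'$ span $\Fil^2$ and $V_\C=\Fil^2\oplus\overline{\Fil^2}$. So the map is open, and it takes rational values on a dense set. The corresponding $t$ are attractor points.

\smallskip
\emph{Finiteness.} Let $t$ be algebraic and not one of the exceptions in Theorem~\ref{th2}. Suppose that $\gamma$ satisfies \eqref{attr}. Complex conjugation is a homeomorphism from $X_t(\C)$ to $X_{\bar t}(\C)$, and we use it to identify $H^3(X_{\bar t},\Q)$ with $V$. If $\omega\in V_\C$ is the class of $\Omega(t)$, then the class of $\Omega(\bar t)$ is $\bar\omega$.

Apply the period-orbit theorem to $H=H^3(X_t)\oplus H^3(X_{\bar t})$, taking $\Omega(t)$ and $\Omega(\bar t)$ among the basis vectors. It gives a connected group $G\subset\operatorname{GSp}(V)\times\operatorname{GSp}(V)$. The condition $\gamma\wedge\omega\wedge\bar\omega=0$ is a system of polynomial relations with rational coefficients. Therefore
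\begin{equation}
\label{wedge}
\gamma\wedge g_1\omega\wedge g_2\bar\omega=0\qquad\text{for all $(g_1,g_2)\in G(\C)$}.
\end{equation}

Take $k$ to be Galois over $\Q$, with $t\in k$. Complex conjugation, as an element of $\Gal(\Qb/\Q)$, normalises $\Gal(\Qb/k)$ and acts on $(V\oplus V)\otimes\Q_2$ by exchanging the summands. So $G$ is stable under this exchange, and its two projections coincide. By Theorem~\ref{th2} they act irreducibly on $V_\C$. Their derived group $S$ is therefore $\Sp_4$ or $\Sym^3\operatorname{SL}_2$.

The Lie algebra of $S$ is simple and has only inner automorphisms. By Goursat's lemma, the derived group of $G_\C$ is either $S\times S$ or the graph of conjugation by some $P\in S(\C)$. In the first case put $P=1$. In the second case, stability under the exchange forces $P^2=\pm1$. In both cases \eqref{wedge} gives
\begin{equation}
\label{wedge2}
\gamma\wedge g\omega\wedge Pg\omega_1=0\quad\text{for all $g\in S(\C)$},\qquad\omega_1=P^{-1}\bar\omega.
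\end{equation}

Choose $g$ so that $g\omega$ and $g\omega_1$ both have a non-zero component of highest weight. Act further by a regular dominant cocharacter and pass to the limit, so that both lines tend to the highest weight line. Then act by an arbitrary element of $S(\C)$. We obtain
$$
\gamma\wedge z\wedge Pz=0
$$
for every $z$ in the orbit of a highest weight vector. This orbit is an irreducible variety that spans $V_\C$.

Suppose that $P$ is not scalar. It is symplectic with $P^2=\pm1$, so it has two eigenspaces, each of dimension $2$. For general $z$ in the orbit both components $z_+$ and $z_-$ are non-zero, and $\gamma$ lies in their span. One component of $\gamma$, say $\gamma_+$, is non-zero. Then $z_+$ is proportional to $\gamma_+$, and the orbit lies in a hyperplane. This is impossible.

So $P$ is scalar. Now \eqref{wedge2} says that $g^{-1}\gamma$ lies in the plane spanned by $\omega$ and $\bar\omega$ for all $g\in S(\C)$. This contradicts the irreducibility of $S$. Hence every algebraic attractor point is one of the finitely many exceptions in Theorem~\ref{th2}.

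\smallskip
\emph{Fields of definition.} Suppose that $t$ is transcendental and that $X_t$ has a model over $\Qb$. Applying automorphisms of $\C$ over $\Qb$, we find that $X_{t'}\cong X_t$ for every transcendental $t'$. But the period map is non-constant, so a given Hodge structure occurs for only countably many parameters.
\end{proof}

The same two ingredients give more. In the examples below, $t$ is algebraic and is not an exception in Theorem~\ref{th2}. The group $G$ is the one attached to $H^3(X_t)$, so the orbit $G(\C)\omega$ is irreducible and spans $V_\C$.

\begin{example}
The four periods of $\Omega(t)$ over a basis of $H_3(X_t,\Q)$ are linearly independent over $\Qb$. Indeed, suppose that a non-zero linear form with algebraic coefficients vanishes at $\omega$. The product of its conjugates has rational coefficients, so it vanishes on $G(\C)\omega$. Then one of the factors vanishes on the whole orbit, which is impossible.
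\qed
\end{example}

\begin{example}
The Hodge structure $H^3(X_t,\Q)$ has only scalar endomorphisms. An endomorphism $\epsilon$ satisfies the rational relations $\omega\wedge\epsilon\omega=0$. So the whole orbit consists of eigenvectors of $\epsilon$, and by irreducibility it lies in one eigenspace. In particular, only finitely many algebraic members of the pencil have complex multiplication. Gukov and Vafa \cite{GV} expected such scarcity for Calabi--Yau threefolds.
\qed
\end{example}

\section{Conclusion}
\label{s6}

The proof of Theorem~\ref{th1} uses \cite{OA} only through \eqref{wedge}. Grothendieck's period conjecture would give the same relation, with $G$ replaced by the connected motivic Galois group, which contains the connected $2$-adic monodromy group. So, independently of \cite{OA}, our argument shows that the conjectures of Grothendieck and Moore cannot both be true.

Lemma~\ref{l5} gives no bound for the exceptional set, and we cannot name a particular charge $\gamma$ whose attractor point is transcendental. We also do not decide whether attractors of rank two are algebraic. The Hodge conjecture predicts that they are, and Theorem~\ref{th1} would then leave only finitely many of them in the pencil.

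Finally, the argument needs the slope spaces in Lemma~\ref{l3} to be simple. For the mirror quintic this fails at the prime $2$, where all four slopes of the Fermat fibre equal $3/2$. A period-orbit theorem at odd primes would be the natural way to reach that family.

\end{document}
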